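\documentclass[10pt, a4paper, oneside, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PD}{\mathbb{S}_{++}^p}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Risk}{\mathcal{R}}
\newcommand{\Pred}{\mathcal{Q}}
\newcommand{\Capa}{\mathcal{C}}
\newcommand{\Info}{\mathsf{I}}
\newcommand{\KL}[2]{D_{\rm KL}\big(#1\,\big\|\,#2\big)}
\newcommand{\Tr}[1]{\operatorname{Tr}\left[#1\right]}
\newcommand{\Hess}{\nabla^2_{\C}}
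\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\Let}{\coloneqq}

\title[Minimax Inverse Covariance Estimation]{Minimax Inverse Covariance Estimation under Arbitrary Structure:\\ The Monge--Amp\`ere Estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize how well the inverse covariance matrix of a $p$-dimensional Gaussian random vector can be estimated under Stein's loss, for every set of admissible precision matrices and in every dimension. We prove that any predictive distribution based on $n$ samples, Gaussian or not, is matched in Kullback-Leibler risk by a Gaussian distribution based on $n+2$ samples, simultaneously at all true precision matrices. One additional sample is not enough. The minimax Stein risk therefore equals a conditional channel capacity up to a shift of two in the sample size. The key construction reads two samples as one complex vector and evaluates the complex Hessian of a solution to a Monge--Amp\`ere equation. Without structural information, we obtain an oracle inequality with leading constant one that requires no bounds on eigenvalues. For precision matrices with $s$ nonzero entries above the diagonal, we prove a risk bound that holds for all $n\ge2$ and is logarithmic in the condition number. We also show that the minimax risk is $(2+o(1))\,s\log(p^2/s)/n$ in a wide regime that includes $p\gg n$.
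\end{abstract}

\maketitle

\section{Introduction}

Discriminant rules, minimum variance portfolios and Gaussian graphical models all depend on a covariance matrix through its inverse, the \emph{precision matrix}. Suppose that $\xi_1,\ldots,\xi_n\in\R^p$ are independent samples from $\PP_{X_0}\Let\mathcal N(0,X_0^{-1})$ with unknown $X_0\succ0$. An unknown mean would cost one sample, because $n+1$ uncentered samples can be rotated into $n$ independent centered ones and their average. The standard coordinate-free measure of the error of an estimate $X\succ0$ is Stein's loss
\begin{equation}\label{eq:loss}
L(X,X_0)\Let\Tr{X_0^{-1}X}-\log\det(X_0^{-1}X)-p=2\,\KL{\PP_{X_0}}{\PP_X}.
\end{equation}

When $p>n$ the sample covariance matrix is singular, and some regularization is needed. Nguyen, Kuhn and Mohajerin Esfahani~\cite{NKM} minimize the worst case of~\eqref{eq:loss} over a Wasserstein ball of normal distributions. They encode prior knowledge in a set $\X$ of admissible precision matrices, and they show how to compute the resulting estimator when $\X$ is unrestricted or prescribes a sparsity pattern. Their work raises a basic statistical question: given $\X$, how small can Stein's loss be made? The relevant benchmark is the minimax risk
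\begin{equation}\label{eq:minimax}
\Risk_n(\X)\Let\inf_{\wh X}\ \sup_{X_0\in\X}\ \EE_{X_0}\big[L(\wh X,X_0)\big],
\end{equation}
where $\wh X$ ranges over all positive definite estimators based on $n$ samples.

This question has been studied one model at a time. If $\X$ is unrestricted, then~\eqref{eq:minimax} can be computed by invariance, and it is finite only for $n\ge p+2$ \cite{JS,KG}. If $p/n$ converges, nonlinear shrinkage is asymptotically optimal among rotation equivariant estimators~\cite{LW}. For sparse precision matrices, rates in matrix norms are known up to constants, under bounds on the eigenvalues combined with incoherence, row sum or sample size conditions \cite{CLZ,RWRY,RBLZ}. Bounds on the condition number can be avoided if the goal is to recover the graph \cite{KKMM,MVL} or to estimate the distribution in total variation~\cite{DMR}. The total variation bounds are informative only when $n$ exceeds the number of parameters.

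General theories of estimation do not settle the matter. Minimum complexity estimators and tempered posteriors are controlled in Hellinger or R\'enyi divergences \cite{BC,Zhang}. These grow at most logarithmically when an estimate overstates the precision in some direction, whereas Stein's loss grows linearly. Aggregation in Kullback-Leibler loss within a model is known for bounded parameter sets or bounded log-densities \cite{BDDF,JRT}; exponential weighting of fitted graphical models is studied in~\cite{Liu}.

The situation is much better if one may report an arbitrary \emph{predictive distribution} for the next sample. Its minimax Kullback-Leibler risk is governed by mutual information and metric entropy, and Bayesian mixtures satisfy sharp oracle inequalities with no boundedness assumption \cite{Catoni,HO,YB}. However, a mixture of normal distributions is not normal and supplies no precision matrix. Such mixtures are known to outperform normal plug-in distributions \cite{Aitchison,Murray}, and matching their moments can be very costly. For example, the equal mixture of $\mathcal N(0,1)$ and $\mathcal N(0,K)$ is within divergence $\log2$ of both components, but the best normal distribution incurs a worst-case divergence of order $\log K$.

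For an unknown \emph{mean}, estimation and prediction are tied together by the relation between mutual information and mean squared error \cite{GLX,GSV}, which extends to other infinitely divisible channels~\cite{JVW}. That relation is proved by treating the sample size as a continuous variable. This route is closed for covariance matrices, because Wishart distributions with $p\ge2$ are not infinitely divisible~\cite{Levy}.

In this paper we show that a sharp relation nevertheless holds. We read two real samples as one complex vector $z$, and we estimate $X_0$ by the real part of the complex Hessian of a function $\phi$ at $z$. Gaussian integration by parts bounds the risk of this estimator by the expectation of a Monge--Amp\`ere expression in $\phi$. Yau's solution of the Calabi conjecture~\cite{Yau} then allows us to make this expression match the negative log-density of any finite normal mixture, up to an arbitrarily small error.

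The ingredients have their own history. Integration by parts underlies the analysis of exponential weights for normal means~\cite{LB}, and it is combined with the real Monge--Amp\`ere equation in transport proofs of functional inequalities \cite{CE,Fathi}. Our equation is of the weighted type introduced by Berman and Witt Nystr\"om~\cite{BWN} as a complex analogue of optimal transport. Removing a polynomial weight by adding dimensions is a known device in K\"ahler geometry; see~\cite{AJL}. To our knowledge, these equations have not been connected to Stein's loss before.

Our contributions are the following.
\begin{itemize}
\item We prove that every predictive distribution is dominated by a precision matrix estimator that uses two more samples. The comparison holds at every $X_0\succ0$ and loses no constant factor.
\item We deduce that $\Risk_{n+2}(\X)\le\Capa_{n,2}(\X)\le\Risk_n(\X)$ for every $\X$, $n$ and $p$, where $\Capa_{n,2}(\X)$ is the largest information that two samples can add to $n$ earlier ones.
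\item We show that one estimator can compete with any $M$ candidate matrices at an additive cost of $(2/n)\log M$, however ill-conditioned they or $X_0$ may be.
\item For sparse precision matrices with unknown graph, we obtain a risk bound for every $n\ge2$ that is logarithmic in the condition number, and we find the exact asymptotic minimax risk.
\item We show that the information inequality is an equality for $p=1$, and that no inequality of this kind holds with one additional sample.
\end{itemize}
These results identify what is statistically possible. We do not claim that the estimators can be computed in polynomial time, and they need not take values in $\X$.

Section~\ref{sec:reformulation} reformulates the estimation problem in terms of information. Section~\ref{sec:oracle} derives oracle inequalities that assume no structure, and Section~\ref{sec:sparse} treats sparse precision matrices. Section~\ref{sec:extremal} exhibits the priors that make our inequalities tight.

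\textbf{Notation.} We write $\PD$ for the real symmetric positive definite $p\times p$ matrices and $\|\cdot\|$ for the Euclidean and Frobenius norms. The loss $L(\cdot,X_0)$ is convex, and it is lower semicontinuous on the positive semidefinite cone if we set it to $+\infty$ at singular matrices. We abbreviate $(\xi_j,\ldots,\xi_n)$ by $\xi_{j:n}$ and the $k$-fold product of $\PP_X$ by $\PP_X^k$. Mutual information is denoted by $\Info$, and entropy (discrete or differential) by $h$. Logarithms are natural, and $C$ is a universal constant that may change between lines. For a smooth $\phi:\C^p\to\R$ and $z=a+\mathrm ib$, the complex Hessian $\Hess\phi$ is the Hermitian matrix with entries $\partial^2\phi/\partial z_j\partial\bar z_l$. We use that $\operatorname{Re}\Hess\phi=\frac14(\nabla_a^2\phi+\nabla_b^2\phi)$, and we set $D\phi\Let\frac12(a^\top\nabla_a\phi+b^\top\nabla_b\phi)$.

\section{Information-Theoretic Reformulation}\label{sec:reformulation}

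We begin with the objects against which our estimators compete.

\begin{definition}[Predictive distributions]
For integers $n\ge0$ and $k\ge1$, an $(n,k)$-predictive distribution $\wh\Q$ is a probability distribution on $(\R^p)^k$ that depends measurably on $\xi_{1:n}$.
\end{definition}

An estimator $\wh X$ gives rise to the predictive distribution $\PP_{\wh X}^k$, and by~\eqref{eq:loss} its divergence from $\PP_{X_0}^k$ is $\frac k2L(\wh X,X_0)$. Our main result is a converse.

\begin{theorem}[Estimation versus prediction]\label{thm:main}
Let $n\ge0$ and $k\ge2$. For every $(n,k)$-predictive distribution $\wh\Q$ there is an estimator $\wh X$ based on $n+k$ samples such that
\begin{equation}\label{eq:main}
\EE_{X_0}\big[L(\wh X,X_0)\big]\le\frac2k\,\EE_{X_0}\Big[\KL{\PP_{X_0}^k}{\wh\Q}\Big]\qquad\forall X_0\in\PD.
\end{equation}
\end{theorem}

The proof requires some preparation. We use the Calabi--Yau theorem only on the complex projective space $\CP^d$. Let $\omega$ be its Fubini--Study form. Means are taken with respect to the normalized volume of $\omega$, which is the law of the line spanned by a standard complex normal vector in $\C^{d+1}$.

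\begin{proposition}[Calabi \cite{Calabi} and Yau \cite{Yau}]\label{prop:yau}
If $f:\CP^d\to(0,\infty)$ is smooth and has mean one, then there is a unique smooth $\psi:\CP^d\to\R$ with mean zero such that $\omega+\mathrm i\partial\bar\partial\psi$ is positive and $(\omega+\mathrm i\partial\bar\partial\psi)^d=f\omega^d$. In a standard affine chart $\C^d$, the function $\Phi(y)=\log(1+\|y\|^2)+\psi(y)$ thus satisfies
\begin{equation}\label{eq:yau}
\Hess\Phi(y)\succ0\qquad\text{and}\qquad\det\Hess\Phi(y)=f(y)\,(1+\|y\|^2)^{-(d+1)}.
\end{equation}
\end{proposition}

If $\xi_1$ and $\xi_2$ are independent samples from $\PP_X$, then $z=(\xi_1+\mathrm i\xi_2)/\sqrt2$ has the density
\[
\varrho_X(z)\Let\pi^{-p}\det(X)\,e^{-z^*Xz}
\]
on $\C^p$. This density does not change when $z$ is multiplied by a complex number of modulus one. That symmetry is what the second sample provides, and the next lemma exploits it.

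\begin{lemma}[Monge--Amp\`ere inequality]\label{lem:MA}
Let $q$ be a convex combination of finitely many densities $\varrho_X$ with $X\in\PD$, and let $\eps>0$. Then there is a smooth $\phi:\C^p\to\R$ with bounded first and second derivatives such that, for all $z\in\C^p$,
\begin{equation}\label{eq:MA}
\Hess\phi(z)\succ0\qquad\text{and}\qquad D\phi(z)-\log\det\Hess\phi(z)\le-\log\big(\pi^pq(z)\big)+\eps.
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $N\ge1$, set $d=p+N$, and write the points of $\CP^d$ as $[z:w]$ with $z\in\C^p$ and $w\in\C^{N+1}$. If $(z,w)$ is standard complex normal, then $\|w\|^2$ has the density $t^Ne^{-t}/N!$. Hence $z/\|w\|$ has the density
\[
\rho(\zeta)=\int_0^\infty\pi^{-p}t^pe^{-t\|\zeta\|^2}\,\frac{t^Ne^{-t}}{N!}\,\mathrm dt=\frac{d!}{\pi^pN!}\,(1+\|\zeta\|^2)^{-(d+1)}.
\]
For $w\ne0$ we define
\[
f([z:w])\Let\frac1{N+1}+\frac N{N+1}\,\frac{q(z/\|w\|)}{\rho(z/\|w\|)},
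\]
and for $w=0$ we set $f=1/(N+1)$. Rescaling $(z,w)$ multiplies $z/\|w\|$ by a number of modulus one, which affects neither $q$ nor $\rho$. Thus $f$ is well defined. It is positive, and its mean is one because $\int(q/\rho)\rho=1$.

It is also smooth. This is clear where $w\neq0$. Near a point with $w=0$, use a chart in which one coordinate of $z$ equals $1$. Each component $\varrho_X$ of $q$ then contributes a smooth function multiplied by $g(\|w\|^2/z^*Xz)$, where $g(t)=t^{-(d+1)}e^{-1/t}$ extends smoothly by zero to $t\le0$.

Let $\psi$ be the function provided by Proposition~\ref{prop:yau}. For every unitary $U$, the map $[z:w]\mapsto[z:Uw]$ preserves $\omega$ and $f$. By uniqueness it also preserves $\psi$. Therefore $\psi([z:w])=\psi_0(z/\|w\|)$ for $w\ne0$, where $\psi_0(z)\Let\psi([z:e_1])$ and $e_1$ is the first basis vector of $\C^{N+1}$. The function $\psi_0$ is the restriction to $\C^p$ of a smooth function on $\CP^p$. The coordinate vector fields of $\C^p$ extend smoothly to $\CP^p$, because translations extend to projective transformations. By compactness, all derivatives of $\psi_0$ are bounded. Consequently,
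\[
\varphi(z)\Let\log(1+\|z\|^2)+\psi_0(z)
\]
has bounded first and second derivatives.

Now consider the chart $w=(1,u)$ with $u\in\C^N$. In this chart the function $\Phi$ of Proposition~\ref{prop:yau} equals
\[
\Phi(z,u)=\Psi(z,\|u\|^2),\qquad\text{where}\qquad\Psi(z,t)\Let\log(1+t)+\varphi\big(z/\sqrt{1+t}\big).
\]
We have $\Psi(z,0)=\varphi(z)$ and $\partial_t\Psi(z,0)=1-D\varphi(z)$. At $u=0$, the complex Hessian of $\Phi$ is therefore block diagonal with blocks $\Hess\varphi(z)$ and $(1-D\varphi(z))I_N$. By~\eqref{eq:yau} both blocks are positive definite, and
\[
(1-D\varphi(z))^N\det\Hess\varphi(z)=\frac{\pi^pN!}{d!}\,f([z:e_1])\,\rho(z)\ge\frac{N!}{d!}\,\frac N{N+1}\,\pi^pq(z).
\]
Set $\phi=N\varphi$. As $0<1-D\varphi\le e^{-D\varphi}$, we obtain
\[
e^{-D\phi(z)}\det\Hess\phi(z)\ge\frac{N^pN!}{(N+p)!}\,\frac N{N+1}\,\pi^pq(z).
\]
The constant on the right tends to one as $N$ grows. Taking logarithms yields~\eqref{eq:MA} for large $N$.
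\end{proof}

Given such a function $\phi$, we define the \emph{Monge--Amp\`ere estimator} based on two samples as
\begin{equation}\label{eq:estimator}
\wh X_\phi\Let\operatorname{Re}\Hess\phi\big((\xi_1+\mathrm i\xi_2)/\sqrt2\big).
\end{equation}

\begin{proposition}[Risk of the Monge--Amp\`ere estimator]\label{prop:two}
Let $\Q$ be a convex combination of finitely many distributions $\PP_X^2$, and let $\eps>0$. Let $q$ be the corresponding combination of the densities $\varrho_X$, and choose $\phi$ as in Lemma~\ref{lem:MA}. Then $\wh X_\phi\in\PD$, and
\[
\EE_{X_0}\big[L(\wh X_\phi,X_0)\big]\le\KL{\PP_{X_0}^2}{\Q}+\eps\qquad\forall X_0\in\PD.
\]
\end{proposition}

\begin{proof}
Write $z=(\xi_1+\mathrm i\xi_2)/\sqrt2=a+\mathrm ib$ and $A=\Hess\phi(z)$. The complex conjugate of $A$ is positive definite and has the same determinant as $A$. Since $\wh X_\phi=\frac12(A+\bar A)$, we have $\wh X_\phi\in\PD$, and the concavity of $\log\det$ gives $\log\det\wh X_\phi\ge\log\det A$.

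The vectors $a$ and $b$ are independent and have distribution $\mathcal N(0,\frac12X_0^{-1})$. As $\phi$ has bounded first and second derivatives, Gaussian integration by parts gives
\[
\EE_{X_0}[D\phi(z)]=\tfrac14\,\EE_{X_0}\Tr{X_0^{-1}(\nabla_a^2\phi+\nabla_b^2\phi)}=\EE_{X_0}\Tr{X_0^{-1}\wh X_\phi}.
\]
Combining these two observations with~\eqref{eq:MA}, we find
\begin{align*}
\EE_{X_0}\big[L(\wh X_\phi,X_0)\big]&\le\EE_{X_0}\big[D\phi(z)-\log\det A\big]+\log\det X_0-p\\
&\le-\EE_{X_0}[\log q(z)]-p\log\pi+\log\det X_0-p+\eps\\
&=\EE_{X_0}\big[\log\varrho_{X_0}(z)-\log q(z)\big]+\eps,
\end{align*}
where the equality uses $\EE_{X_0}[z^*X_0z]=p$. The last expectation equals $\KL{\PP_{X_0}^2}{\Q}$, because $z$ is an invertible linear function of $(\xi_1,\xi_2)$.
\end{proof}

To pass to more samples, we let $X_0$ be random with a finitely supported prior $\Pi$. The Bayes estimator based on $n$ samples is $(\EE[X_0^{-1}\mid\xi_{1:n}])^{-1}$, and we denote its Bayes risk by $r_n(\Pi)$. We will repeatedly use the standard inequality
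\begin{equation}\label{eq:compensation}
\Info(X_0;\xi_{n+1:n+k}\mid\xi_{1:n})\le\EE\Big[\KL{\PP_{X_0}^k}{\wh\Q}\Big],
\end{equation}
which holds for every $(n,k)$-predictive distribution $\wh\Q$. Indeed, the difference of the two sides is the expected divergence of the conditional law of $\xi_{n+1:n+k}$ given $\xi_{1:n}$ from $\wh\Q$. In particular, equality holds when $\wh\Q$ is this conditional law.

\begin{proposition}[Bayes risk and information]\label{prop:bayes}
For every finitely supported prior $\Pi$ and all $n\ge0$ and $k\ge2$,
\begin{equation}\label{eq:sandwich}
r_{n+k}(\Pi)\le\frac2k\,\Info(X_0;\xi_{n+1:n+k}\mid\xi_{1:n})\le r_n(\Pi).
\end{equation}
\end{proposition}

\begin{proof}
The second inequality follows from~\eqref{eq:compensation} with $\wh\Q=\PP_{\wh X}^k$, where $\wh X$ is the Bayes estimator based on $n$ samples.

For the first inequality, apply Proposition~\ref{prop:two} to the marginal law $\Q$ of $(\xi_1,\xi_2)$. Averaging over $X_0\sim\Pi$ and letting $\eps$ tend to zero gives $r_2(\Pi)\le\Info(X_0;\xi_{1:2})$. The posterior after $j$ samples is again finitely supported. Applying the same bound to this posterior and averaging over $\xi_{1:j}$ yields
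\[
r_{j+2}(\Pi)\le\Info(X_0;\xi_{j+1:j+2}\mid\xi_{1:j})=\Info_j+\Info_{j+1},\qquad\text{where}\quad\Info_j\Let\Info(X_0;\xi_{j+1}\mid\xi_{1:j}).
\]
The sequence $\Info_j=h(\xi_{j+1}\mid\xi_{1:j})-h(\xi_1\mid X_0)$ is nonincreasing, because the samples are exchangeable and conditioning reduces entropy. Hence
\[
r_{n+k}(\Pi)\le\Info_{n+k-2}+\Info_{n+k-1}\le\frac2k\sum_{j=n}^{n+k-1}\Info_j,
\]
and the sum equals the conditional information in~\eqref{eq:sandwich} by the chain rule.
\end{proof}

The last ingredient is a version of the minimax theorem of statistical decision theory. We include a proof because neither the parameter set nor the loss is bounded.

\begin{lemma}[From priors to pointwise bounds]\label{lem:minimax}
Let $F:\PD\to[0,\infty]$ satisfy $r_n(\Pi)\le\int F\,\mathrm d\Pi$ for every finitely supported prior $\Pi$. Then some estimator $\wh X$ based on $n$ samples satisfies $\EE_{X_0}[L(\wh X,X_0)]\le F(X_0)$ for all $X_0\in\PD$.
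\end{lemma}

\begin{proof}
We may assume that $F$ is finite somewhere. Choose $X_1,X_2,\ldots$ such that the pairs $(X_j,F(X_j))$ lie in, and are dense in, the set $\{(X,F(X)):F(X)<\infty\}$.

Fix $J$, and let $S\subseteq\R^J$ consist of all vectors that are componentwise upper bounds on the risks of some estimator at $X_1,\ldots,X_J$. This set is upward closed, and it is convex because the loss is convex. If the vector $(F(X_j)+1/J)_{j\le J}$ were not in $S$, a separating hyperplane would give a prior $\Pi$ on $X_1,\ldots,X_J$ under which every vector in $S$ has mean at least $\int F\,\mathrm d\Pi+1/J$. The Bayes estimator for $\Pi$ ranges over a compact subset of $\PD$, so its risk vector is finite and belongs to $S$. This contradicts the assumption. Thus, some estimator $\wh X_J$ has risk at most $F(X_j)+1/J$ at $X_j$ for all $j\le J$.

Since $L(X,X_1)\ge\frac12\Tr{X_1^{-1}X}-p$, the sequence $(\wh X_J)_J$ is bounded in $L^1(\PP_{X_1}^n)$. Koml\'os' theorem~\cite{Komlos} states that a sequence bounded in $L^1$ has a subsequence whose Ces\`aro means converge almost surely. Call the limit $\wh X$. The convergence holds under every $\PP_{X_0}^n$, as these measures have the same null sets. Discarding finitely many terms does not change the limit. Convexity, lower semicontinuity and Fatou's lemma therefore show that the risk of $\wh X$ at $X_j$ is at most $F(X_j)$ for every $j$. In particular, $\wh X\succ0$ almost surely.

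Finally, if $F(X_0)<\infty$, then $(X_0,F(X_0))$ is a limit of pairs $(X_j,F(X_j))$. The loss and the sampling density are nonnegative and continuous in the true precision matrix. Another application of Fatou's lemma bounds the risk at $X_0$ by $F(X_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F(X_0)$ be the right-hand side of~\eqref{eq:main}. By Proposition~\ref{prop:bayes} and~\eqref{eq:compensation}, we have $r_{n+k}(\Pi)\le\int F\,\mathrm d\Pi$ for every finitely supported prior $\Pi$. The claim follows from Lemma~\ref{lem:minimax}.
\end{proof}

We can now characterize the minimax risk~\eqref{eq:minimax}. For a nonempty set $\X\subseteq\PD$, define the minimax predictive risk and the conditional capacity by
\[
\Pred_n(\X)\Let\inf_{\wh\Q}\ \sup_{X_0\in\X}2\,\EE_{X_0}\Big[\KL{\PP_{X_0}}{\wh\Q}\Big]\qquad\text{and}\qquad\Capa_{n,k}(\X)\Let\sup_\Pi\ \Info(X_0;\xi_{n+1:n+k}\mid\xi_{1:n}).
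\]
Here $\wh\Q$ ranges over the $(n,1)$-predictive distributions and $\Pi$ over the finitely supported priors on $\X$. The number $\Capa_n(\X)\Let\Capa_{0,n}(\X)$ is the Shannon capacity of the channel from $X_0\in\X$ to $n$ samples.

\begin{corollary}[Minimax risk]\label{cor:minimax}
For every nonempty $\X\subseteq\PD$, the following hold:
\begin{itemize}
\item[(i)] $\Risk_{n+2}(\X)\le\Pred_n(\X)\le\Risk_n(\X)$ for all $n\ge0$;
\item[(ii)] $\Risk_{n+k}(\X)\le\frac2k\,\Capa_{n,k}(\X)\le\Risk_n(\X)$ for all $n\ge0$ and $k\ge2$;
\item[(iii)] $\frac2n\big(\Capa_{2n}(\X)-\Capa_n(\X)\big)\le\Risk_n(\X)\le\frac2n\,\Capa_n(\X)$ for all $n\ge2$ with $\Capa_n(\X)<\infty$.
\end{itemize}
\end{corollary}

\begin{proof}
The first inequality in~(i) is Theorem~\ref{thm:main} with $k=2$, applied to the product of an $(n,1)$-predictive distribution with itself. The second follows from~\eqref{eq:loss}.

Apply Lemma~\ref{lem:minimax} to a function $F$ that is constant on $\X$ and infinite elsewhere. This shows that
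\begin{equation}\label{eq:supprior}
\Risk_n(\X)=\sup_\Pi r_n(\Pi),
\end{equation}
where $\Pi$ ranges over the finitely supported priors on $\X$. Taking suprema in~\eqref{eq:sandwich} proves~(ii). Assertion~(iii) follows from~(ii), because the chain rule implies that $\Capa_{n,n}(\X)\ge\Capa_{2n}(\X)-\Capa_n(\X)$.
\end{proof}

By~(i), every upper or lower bound on the minimax predictive risk of a centered Gaussian model transfers to Stein's loss with the same constant. By~(iii), $\Risk_n(\X)$ has the order of $\Capa_n(\X)/n$ whenever doubling the sample size increases the capacity by a fixed factor.

\section{Oracle Inequalities without Structural Information}\label{sec:oracle}

In this section nothing is assumed about $X_0$. We show that any family of candidate matrices can be aggregated into one precision matrix at the cost that is familiar from mixture predictors.

\begin{theorem}[Sharp oracle inequality]\label{thm:oracle}
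For every probability measure $w$ on $\PD$ and every $n\ge2$, there is an estimator $\wh X$ based on $n$ samples such that
\[
\EE_{X_0}\big[L(\wh X,X_0)\big]\le\inf_v\left\{\int L(X,X_0)\,v(\mathrm dX)+\frac2n\,\KL{v}{w}\right\}\qquad\forall X_0\in\PD,
\]
where $v$ ranges over all probability measures on $\PD$. In particular, if $w$ is discrete, then
\begin{equation}\label{eq:oracle}
\EE_{X_0}\big[L(\wh X,X_0)\big]\le\inf_X\left\{L(X,X_0)+\frac2n\log\frac1{w(X)}\right\}\qquad\forall X_0\in\PD.
\end{equation}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} to the $(0,n)$-predictive distribution $\Q=\int\PP_X^n\,w(\mathrm dX)$. The distributions $\PP_{X_0}^n$ and $\Q$ are the second marginals of $v\otimes\PP_{X_0}^n$ and $w(\mathrm dX)\,\PP_X^n(\mathrm d\xi_{1:n})$, respectively. The data processing inequality and the chain rule thus give
\[
\KL{\PP_{X_0}^n}{\Q}\le\KL{v}{w}+\frac n2\int L(X,X_0)\,v(\mathrm dX).
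\]
This proves the first claim. The second is the special case in which $v$ is a point mass.
\end{proof}

\begin{remark}[Bayes estimators]
If $X_0$ is drawn from $w$, integrating~\eqref{eq:main} for the mixture $\Q$ above shows that the Bayes risk is at most $\frac2n\Info(X_0;\xi_{1:n})$. This bound holds for every proper prior, and it is achieved by the ordinary Bayes estimator, namely the inverse of the posterior mean of the covariance matrix. No Monge--Amp\`ere equation has to be solved to benefit from it.
\end{remark}

Theorem~\ref{thm:oracle} turns covering numbers into risk bounds. For $\kappa\ge1$, let $\X_\kappa\Let\{X\in\PD:\kappa^{-1}I\preceq X\preceq\kappa I\}$. Stein's loss is the Bregman divergence of $-\log\det$, whose Hessian has eigenvalues in $[\kappa^{-2},\kappa^2]$ on the convex set $\X_\kappa$. Therefore,
\begin{equation}\label{eq:bregman}
\frac1{2\kappa^2}\,\|X-X_0\|^2\le L(X,X_0)\le\frac{\kappa^2}2\,\|X-X_0\|^2\qquad\forall X,X_0\in\X_\kappa.
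\end{equation}
We also use the following volume bound: a $\delta$-separated subset of an $m$-dimensional Euclidean space has at most $(1+2t)^m$ points in any ball of radius $t\delta$.

\begin{corollary}[Parametric families]\label{cor:param}
Let $\X\subseteq\X_\kappa$ be the image of a subset of the unit ball of $\R^m$ under a $\Lambda$-Lipschitz map, where $\Lambda>0$. Then, for all $p$ and all $n\ge2$,
\[
\Risk_n(\X)\le\frac{2m}n\log\big(1+2\kappa\Lambda\sqrt n\big)+\frac1{2n}.
\]
\end{corollary}

\begin{proof}
Take a maximal $\delta$-separated set of parameters with $\delta=1/(\kappa\Lambda\sqrt n)$. It has at most $(1+2/\delta)^m$ points, and every parameter lies within distance $\delta$ of one of them. Let $w$ be uniform on the image of this set, and combine~\eqref{eq:oracle} with~\eqref{eq:bregman}.
\end{proof}

The corollary does not require $n$ to exceed $m$ or $p$, and it assumes neither convexity nor identifiability. It applies, for instance, to factor models, Kronecker products and latent variable graphical models. Ill-conditioning enters only through a logarithm. By mixing the corresponding measures $w$, one obtains a single estimator that adapts to countably many such families.

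\section{Minimax Risk with Sparsity Information}\label{sec:sparse}

We now assume that $X_0$ is sparse but that the positions of its zeros are unknown. For $1\le s\le\binom p2$ and $\kappa\ge2$, let $\X_{s,\kappa}$ be the set of all $X\in\X_\kappa$ with at most $s$ nonzero entries above the diagonal, and put
\[
\lambda\Let\log(p^2/s).
\]

\begin{theorem}[Sparse precision matrices]\label{thm:sparse}
The following hold.
\begin{itemize}
\item[(i)] For all $p\ge2$ and $n\ge2$ there is an estimator $\wh X$, which depends on neither $s$ nor $\kappa$, such that
\[
\sup_{X_0\in\X_{s,\kappa}}\EE_{X_0}\big[L(\wh X,X_0)\big]\le\frac{2s\lambda+C(p+s)\log(\kappa n)}n\qquad\text{for all $s$ and $\kappa$.}
\]
\item[(ii)] Let $p\to\infty$, and let $n$, $s\ge p$ and $\kappa$ depend on $p$ in such a way that $\log\kappa+\log\log(np)=o(\lambda)$ and $(s/p)^2\lambda=o(n)$. Then
\[
\Risk_n(\X_{s,\kappa})=(2+o(1))\,\frac{s\log(p^2/s)}n.
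\]
\end{itemize}
\end{theorem}

For example, if the average degree $2s/p\ge2$ is fixed and $\kappa=p^{o(1)}$, then~(ii) covers all sample sizes with $\log p\ll n\le p^{O(1)}$. The formula is the analogue of the classical minimax risk for a sparse normal mean~\cite{DJHS}. To our knowledge, no exact constant was previously known for sparse precision matrices.

We first isolate the lower bound. Its proof reads the risk off the growth of the mutual information, as is done in the study of all-or-nothing phenomena~\cite{NWZ}.

\begin{proposition}[Lower bound]\label{prop:lower}
If $s\ge p$, $\lambda\to\infty$ and $(s/p)^2\lambda=o(n)$, then $\Risk_n(\X_{s,2})\ge(2-o(1))\,s\lambda/n$.
\end{proposition}

\begin{proof}
Let $G$ be uniformly distributed over the graphs on $p$ vertices with $s$ edges and maximum degree at most $\Delta\Let\lceil4s/p\rceil$. Build such a graph one edge at a time. At every step at most $p/2$ vertices have degree $\Delta$. As $s=o(p^2)$, at least $p^2/10$ choices remain for the next edge when $p$ is large. Hence there are at least $(p^2/10)^s/s!$ such graphs, and
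\begin{equation}\label{eq:entropy}
h(G)\ge s(\lambda-\log10).
\end{equation}

Fix $\eta\in(0,1)$. Let $A$ be the adjacency matrix of $G$, and let $\Pi$ be the law of
\[
X_0=I+\theta A,\qquad\text{where}\qquad\theta^2=2(1-\eta)\lambda/n.
\]
The operator norm of $\theta A$ is at most $\Delta\theta$, which tends to zero by assumption. Thus $X_0\in\X_{s,2}$ for large $p$, and a Taylor expansion gives $L(I,X_0)=(1+o(1))\frac12\theta^2\|A\|^2=(1+o(1))s\theta^2$. By~\eqref{eq:compensation} with $\wh\Q=\PP_I^n$, we obtain
\begin{equation}\label{eq:infolow}
\Info(X_0;\xi_{1:n})\le(1-\eta+o(1))\,s\lambda.
\end{equation}

Next, we show that $n'\Let\lceil n(1+\eta^2)/(1-\eta)\rceil$ samples reveal almost all of $G$. The covariance matrix equals
\[
\Sigma=X_0^{-1}=I-\theta A+\theta^2AX_0^{-1}A,
\]
and every entry of the last term is at most $2\Delta\theta^2=o(\theta)$ in absolute value. Let $\wh\Sigma$ be the average of $\xi_l\xi_l^\top$ over $l\le n'$. Given $G$, each off-diagonal entry of $\wh\Sigma$ is an average of independent, uniformly subexponential random variables with variance $1+o(1)$. Note that $\theta\to0$ and $n'\theta^2/2\ge(1+\eta^2)\lambda$. For every fixed $u>0$, Bernstein's inequality \cite[Corollary~2.11]{BLM} therefore gives
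\[
\PP\big[\,|\wh\Sigma_{ij}-\Sigma_{ij}|\ge u\theta\,\big|\,G\,\big]\le2\exp\big(-(u^2(1+\eta^2)-o(1))\lambda\big)
\]
uniformly over $G$ and $i\ne j$.

Fix $t<1$ with $t>(1+\eta^2)^{-1/2}$, and let $\wh G$ contain the edge $ij$ whenever $\wh\Sigma_{ij}\le-t\theta$. Each edge of $G$ is missed with probability $o(1)$. Each non-edge is included with probability $o(e^{-\lambda})=o(s/p^2)$. Hence $G$ and $\wh G$ differ in $b=o(s)$ pairs on average. By the subadditivity of entropy and the concavity of the binary entropy function,
\[
h(G\mid\wh G)\le b\log(ep^2/b)=o(s\lambda).
\]
Together with~\eqref{eq:entropy}, this shows that $\Info(X_0;\xi_{1:n'})\ge(1-o(1))\,s\lambda$.

We subtract~\eqref{eq:infolow} from this bound and apply the second inequality in~\eqref{eq:sandwich} with $k=n'-n$ to obtain
\[
\Risk_n(\X_{s,2})\ge r_n(\Pi)\ge\frac{2(\eta-o(1))\,s\lambda}{n'-n}=\left(\frac{1-\eta}{1+\eta}-o(1)\right)\frac{2s\lambda}n.
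\]
The claim follows because $\eta$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Put $m=p+s$ and $\delta=\sqrt{m/n}/\kappa$. There are at most $(ep^2/s)^s$ graphs $G$ with $s$ edges. For each of them, let $\mathcal N_G$ be a maximal $\delta$-separated subset of the matrices in $\X_\kappa$ whose off-diagonal support lies in $G$. These matrices lie in an $m$-dimensional space and have norm at most $\kappa\sqrt m$, so that $|\mathcal N_G|\le(1+2\kappa^2\sqrt n)^m$. Let $\mathcal N_{s,\kappa}$ be the union of the sets $\mathcal N_G$. By~\eqref{eq:bregman}, every $X_0\in\X_{s,\kappa}$ has a neighbor $X^\circ\in\mathcal N_{s,\kappa}$ with
\begin{equation}\label{eq:neighbor}
\|X^\circ-X_0\|\le\delta\qquad\text{and}\qquad L(X^\circ,X_0)\le\frac m{2n}.
\end{equation}

For assertion~(i), choose a probability measure $w$ that spreads a mass of at least $2^{-s-j}$ uniformly over $\mathcal N_{s,2^j}$ for all $s$ and all integers $j\ge1$. After rounding $\kappa$ up to a power of two, we have
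\[
\log\frac1{w(X^\circ)}\le s\lambda+Cm\log(\kappa n).
\]
The claim follows from~\eqref{eq:oracle} and~\eqref{eq:neighbor}.

For assertion~(ii), note that the assumptions imply $\lambda\to\infty$ and $n/\lambda\to\infty$. The lower bound is Proposition~\ref{prop:lower}. For the upper bound, we use a small fraction of the samples to remove the factor $\log n$ from~(i). Fix a finitely supported prior $\Pi$ on $\X_{s,\kappa}$, set $n_0=\lceil n/\lambda\rceil$, and let $\widetilde X$ be the Bayes estimator based on $\xi_{1:n_0}$. This estimator takes values in $\X_\kappa$. By~\eqref{eq:bregman} and assertion~(i),
\begin{equation}\label{eq:pilot}
\frac{\EE\|\widetilde X-X_0\|^2}{\delta^2}\le\frac{2\kappa^4n}m\,r_{n_0}(\Pi)\le C\kappa^4\lambda\log(\kappa np).
\end{equation}

Give each $X\in\mathcal N_{s,\kappa}$ the weight $(1+2\|X-\widetilde X\|/\delta)^{-2m}$. By the volume bound, the $i$-th closest point of $\mathcal N_G$ to $\widetilde X$ has weight at most $i^{-2}$. The weights thus sum to at most $2(ep^2/s)^s$. Let $\widetilde w$ denote the normalized weights, and apply~\eqref{eq:compensation} to the $(n_0,n-n_0)$-predictive distribution $\sum_X\widetilde w(X)\,\PP_X^{n-n_0}$. Keeping only the term of $X^\circ$ in this mixture and using~\eqref{eq:neighbor}, we find
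\begin{align*}
\Info(X_0;\xi_{n_0+1:n}\mid\xi_{1:n_0})&\le\EE\left[\log\frac1{\widetilde w(X^\circ)}\right]+\frac m4\\
&\le s\lambda+Cm+2m\,\EE\log\big(3+2\|\widetilde X-X_0\|/\delta\big)\\
&\le s\lambda+Cm\big(\log\kappa+\log\log(np)\big)
\end{align*}
for large $p$. The last step uses Jensen's inequality, \eqref{eq:pilot} and $\lambda\le2\log p$. As $m\le2s$, the final expression is $(1+o(1))\,s\lambda$, uniformly in $\Pi$. Since $n-n_0=(1-o(1))\,n$, Corollary~\ref{cor:minimax}(ii) yields $\Risk_n(\X_{s,\kappa})\le(2+o(1))\,s\lambda/n$.
\end{proof}

\section{Extremal Priors}\label{sec:extremal}

We close by showing that neither the constant nor the number of additional samples in Theorem~\ref{thm:main} can be improved. In dimension one, every prior is extremal.

\begin{proposition}[Equality in dimension one]
If $p=1$, then $r_{n+2}(\Pi)=\Info(X_0;\xi_{n+1:n+2}\mid\xi_{1:n})$ for every finitely supported prior $\Pi$ and every $n\ge0$. Consequently, $\Risk_{n+2}(\X)=\Capa_{n,2}(\X)$ for every nonempty $\X\subseteq(0,\infty)$.
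\end{proposition}

\begin{proof}
By conditioning on $\xi_{1:n}$ we may assume that $n=0$. The sufficient statistic $T=(\xi_1^2+\xi_2^2)/2$ is exponentially distributed with rate $X_0$. Its marginal survival function is $S(t)=\int e^{-Xt}\,\Pi(\mathrm dX)$, and its marginal density is $g=-S'$. The posterior mean of $1/X_0$ equals $S(T)/g(T)$, so the Bayes estimator is the hazard rate $g(T)/S(T)$. As $S(T)$ is uniformly distributed on $(0,1)$, we have
\[
r_2(\Pi)=\EE\log\frac{S(T)}{g(T)}+\EE\log X_0=h(T)-\big(1-\EE\log X_0\big)=h(T)-h(T\mid X_0)=\Info(X_0;\xi_{1:2}).
\]
The last assertion follows from~\eqref{eq:supprior}.
\end{proof}

A two-point prior shows that the shift by two samples is necessary in every dimension.

\begin{proposition}[One sample is not enough]
Let $K>1$ and $\X=\{I,\operatorname{diag}(K^{-1},1,\ldots,1)\}$. Then
\[
\Risk_2(\X)\le\log2\qquad\text{and}\qquad\Pred_0(\X)\le2\log2,\qquad\text{but}\qquad\Risk_1(\X)\ge\tfrac14\log K-1.
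\]
In particular, Theorem~\ref{thm:main} fails for $k=1$, even if its right-hand side is multiplied by an arbitrary constant.
\end{proposition}

\begin{proof}
The bound on $\Risk_2(\X)$ is~\eqref{eq:oracle} with uniform weights. The bound on $\Pred_0(\X)$ is achieved by the equal mixture of the two distributions.

Now let $\Pi$ be uniform on $\X$, and consider one sample. The likelihood ratio of the second matrix against the first is at least $K^{-1/2}$ everywhere, so the second matrix has posterior probability at least $\frac12K^{-1/2}$. The Bayes estimator is therefore diagonal, and its first entry is at most $2/\sqrt K$. Its loss at $X_0=I$ is at least $\log(\sqrt K/2)-1$. Hence $r_1(\Pi)\ge\frac12(\frac12\log K-\log2-1)\ge\frac14\log K-1$.
\end{proof}

\end{document}
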